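\documentclass[twoside,11pt]{amsart}

\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title[Principal Maximal Left Ideals]{Simple Banach Algebras Whose Maximal Left Ideals Are All Principal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every separable C*-algebra embeds in a simple, unital, norm-closed algebra of operators on $\ell^2$ in which each maximal left ideal is algebraically generated by one element. Thus the conjecture of Dales and {\.Z}elazko fails even for simple operator algebras, and even when only one generator is allowed. More precisely, any separable, simple, unital, infinite dimensional C*-algebra can be enlarged so that all of its maximal left ideals become principal and no new ones appear. The enlarged algebra has the least possible density character. In the other direction, we show that the one-generator form of the conjecture holds for Banach algebras in which every spectrum has empty interior.
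\end{abstract}

\maketitle

\section{Introduction}
This article asks how much can be deduced about a Banach algebra from the assumption that its maximal left ideals are finitely generated. We shall find that such an algebra may be simple and may contain any prescribed separable C*-algebra, even if each maximal left ideal needs only one generator. Our method is to adjoin to a C*-algebra one unitary operator for each of its irreducible representations, while leaving out the adjoints of these operators.

The problem goes back to Sinclair and Tullo \cite{ST}, who proved that a Banach algebra is finite dimensional if all of its closed left ideals are finitely generated. For commutative unital algebras, Ferreira and Tomassini \cite{FT} showed that it is enough to assume this of the maximal ideals. Dales and {\.Z}elazko \cite{DZ} proposed that commutativity is unnecessary.

\begin{conjecture}[Dales--{\.Z}elazko]
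A unital Banach algebra in which every maximal left ideal is finitely generated is finite dimensional.
\end{conjecture}

This was verified for C*-algebras by Blecher and Kania \cite{BK}, for the algebra of operators on many Banach spaces by Dales, Kania, Kochanek, Koszmider and Laustsen \cite{DKKKL}, and for group algebras and many Beurling algebras by White \cite{W1,W2}. The same body of work contains some warning signs. Unexpected finitely generated maximal left ideals occur in \cite{DKKKL,KL}, although alongside others that are not finitely generated. In \cite{W2} White gave infinite dimensional Beurling algebras in which all left ideals of finite codimension are finitely generated, and pointed out that a proof of the conjecture would therefore have to deal with ideals of infinite codimension.

In an infinite dimensional, simple, unital algebra every proper left ideal has infinite codimension. Our main theorem shows that the maximal ones can nevertheless all be principal.

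\begin{theorem}\label{main}
Let $C$ be a separable, simple, unital, infinite dimensional C*-algebra. Then there is a unital Banach algebra $A$, containing $C$ isometrically as a unital subalgebra, such that:
\begin{enumerate}
\item[\rm (i)] every maximal left ideal of $A$ has the form $Au$, where $u\in A$ and $\|au\|=\|a\|\ (a\in A)$;
\item[\rm (ii)] the map $M\mapsto M\cap C$ is a bijection from the maximal left ideals of $A$ onto those of $C$;
\item[\rm (iii)] $A$ is simple, and is isometrically isomorphic to a closed unital subalgebra of $\B(\ell^2)$;
\item[\rm (iv)] $A$ has a maximal right ideal which is not finitely generated.
\end{enumerate}
\end{theorem}

In particular the Dales--{\.Z}elazko Conjecture is false, and its hypothesis is not left-right symmetric. No maximal left ideal of $C$ itself is finitely generated, since it would then be generated by a projection \cite{BK}, and $C$ has no minimal projections. So the passage from $C$ to $A$ supplies a generator for each maximal left ideal without creating any further ones.

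Because $C$ is arbitrary, the hypothesis of the conjecture places no restriction on the separable subalgebras of an operator algebra.

\begin{theorem}\label{embedding}
Every separable, norm-closed algebra of operators on a Hilbert space embeds isometrically in a simple, unital, closed subalgebra of $\B(\ell^2)$ all of whose maximal left ideals are principal.
\end{theorem}

These algebras have density character $\cc=2^{\aleph_0}$, and the generators of their maximal left ideals have a whole disc as spectrum. Our last two results explain both features. Each of them establishes a form of the conjecture for a class of Banach algebras.

\begin{theorem}\label{density}
Let $C$ be as in Theorem \ref{main}, and let $B$ be a unital Banach algebra containing $C$ isometrically as a unital subalgebra. If the density character of $B$ is less than $\cc$, then $B$ has a maximal left ideal which is not finitely generated.
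\end{theorem}

\begin{theorem}\label{thin}
Let $B$ be a unital Banach algebra in which each maximal left ideal is generated by a single element whose spectrum does not have $0$ as an interior point. Then $B$ is finite dimensional.
\end{theorem}

For example, an infinite dimensional unital Banach algebra has a non-principal maximal left ideal if its radical has finite codimension, or more generally if all of its elements have countable spectrum.

We briefly describe the proof of Theorem \ref{main} and its antecedents. Given a pure state of $C$, we construct a unitary operator which belongs to $C$ `away from' that state, and which carries the state to an inequivalent one. The model is the canonical unitary in the crossed product of a Cantor minimal system, viewed from one of Putnam's orbit-breaking subalgebras \cite{Pu}. To find such unitaries in general we use excision of pure states \cite{AAP} and a dyadic branching argument in the style of Glimm \cite{Gli}. The idea of adjoining unitaries so as to fuse irreducible representations comes from Akemann and Weaver's work on Naimark's problem \cite{AW}. We also recall, though we have not been able to check, that a 2026 preprint of R.~Tanaka on Naimark's problem fuses all the irreducible representations of the CAR algebra in one step. We claim no priority for that self-adjoint idea, which enters our argument in Lemma \ref{envelope}.

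The point here is that, when the adjoint is omitted, the new unitary generates a maximal left ideal. We must then show that the resulting non-self-adjoint algebra has no unforeseen simple modules. For this we direct the unitaries along a well-ordering, and combine a calculus of fractions with a perturbation argument. No additional set-theoretic axioms are used. Theorem \ref{thin} rests on a non-commutative analogue, for one generator, of a theorem of Gleason \cite{Gle}, proved by a method that goes back to Kato \cite{Ka}.

\section{Notation and Terminology}

All algebras are complex, and the identity of a unital Banach algebra has norm one. Let $B$ be such an algebra. A left ideal is \textit{finitely generated} if it equals $Bb_1+\cdots+Bb_k$ for some $b_1,\ldots,b_k\in B$, and \textit{principal} if we can take $k=1$. No closure is involved in either definition. The algebra $B$ is \textit{simple} if its only two-sided ideals are $\{0\}$ and $B$. A maximal left ideal $M$ is closed and satisfies $\dist(1,M)=1$, and the annihilator of each non-zero vector in a simple left $B$-module is a maximal left ideal. The \textit{density character} of $B$ is the least cardinality of a dense subset.

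An operator on a Banach space is invertible if it is a norm limit of invertible operators and is either bounded below or surjective. Consequently, along a norm-continuous path of operators that are all bounded below, either every operator is invertible or none is.

We need the following facts about a unital C*-algebra $B$, all of which are in \cite[Chapter 5]{Mu}. For a state $\phi$ write $L_\phi=\{b\in B:\phi(b^*b)=0\}$. The map $\phi\mapsto L_\phi$ is a bijection from the pure states onto the maximal left ideals, and $\ker\phi=L_\phi+L_\phi^*$ when $\phi$ is pure. \textit{Kadison's transitivity theorem} says that, if $B$ acts irreducibly on a Hilbert space $K$, then each $T\in\B(K)$ agrees on any given finite dimensional subspace with an element of $B$, and this element may be taken self-adjoint or unitary if $T$ is. In particular $B\zeta=K$ for every non-zero $\zeta\in K$.

Representations of C*-algebras are unital $*$-representations. A unit vector $\zeta$ in a representation $\tau$ \textit{implements} the state $b\mapsto\langle\tau(b)\zeta,\zeta\rangle$.

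A \textit{peak sequence} for a state $\phi$ on $B$ is a sequence $(e_n)_{n\in\N}$ of positive contractions in $B$ such that $e_ne_{n+1}=e_{n+1}\ (n\in\N)$, and such that $\phi$ is the unique state taking the value $1$ at every $e_n$. The terms of such a sequence commute and decrease, and for $k>n$ we have
$$e_ne_k=e_k,\qquad (1-e_k)(1-e_n)=1-e_n.$$
Every subsequence is again a peak sequence for $\phi$.

\section{The Proofs}
\noindent
Most of this section is devoted to Theorem \ref{main}. We start with the properties of peak sequences. These are essentially contained in \cite{AAP}, but the proof is short.

\begin{lemma}\label{peak}
Let $B$ be a unital C*-algebra, and let $(e_n)$ be a peak sequence for a state $\phi$.
\begin{enumerate}
\item[\rm (i)] The state $\phi$ is pure, and for each $b\in B$ we have
$$\|e_n(b-\phi(b)1)e_n\|\to0\qquad\text{and}\qquad \|be_n\|\to\phi(b^*b)^{1/2}.$$
\item[\rm (ii)] In any representation $\tau$, the operators $\tau(e_n)$ converge strongly to the projection onto their common fixed space. The unit vectors in this space are exactly those that implement $\phi$.
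\end{enumerate}
Moreover, if $B$ is separable, then every pure state of $B$ has a peak sequence.
\end{lemma}

\begin{proof}
(i) The states that equal $1$ at every $e_n$ form a face of the state space, so $\phi$ is pure. For the first limit we may suppose that $b=b^*$ and $\phi(b)=0$. If the limit fails, there are $\eps>0$ and states $\psi_n$ with $|\psi_n(e_nbe_n)|\geq\eps$ for infinitely many $n$. For these $n$ the state $x\mapsto\psi_n(e_nxe_n)/\psi_n(e_n^2)$ equals $1$ at $e_1,\ldots,e_{n-1}$, and has modulus at least $\eps$ at $b$. A weak*-cluster point of these states must be $\phi$, which is a contradiction. The second limit follows on applying the first to $b^*b$, because $\|e_n^2\|=1$.

(ii) The decreasing sequence $(\tau(e_n))$ has a strong limit $E\geq 0$, and $\tau(e_n)E=E$ for all $n$. Hence $E$ is the stated projection. A unit vector $\zeta$ is fixed by the positive contraction $\tau(e_n)$ if and only if $\langle\tau(e_n)\zeta,\zeta\rangle=1$, which gives the second assertion.

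Finally, let $B$ be separable and let $\phi$ be any pure state. Take a dense sequence $(b_j)$ in the unit ball of $L_\phi$, and set $h=1-\sum_j2^{-j}b_j^*b_j$. Then $0\leq h\leq 1$ and $\phi(h)=1$. Any state equal to $1$ at $h$ vanishes on $L_\phi+L_\phi^*$, and so is $\phi$. We may therefore take $e_n=\theta_n(h)$, where $\theta_n\colon[0,1]\to[0,1]$ is continuous, is $0$ on $[0,1-2^{-n}]$, and is $1$ on $[1-2^{-n-1},1]$.
\end{proof}

From now on $C$ is a separable, simple, unital, infinite dimensional C*-algebra. Choose one irreducible representation of $C$ from each unitary equivalence class, let $H_\alpha\ (\alpha\in\Omega)$ be the underlying Hilbert spaces, and regard $C$ as acting on
$$H=\bigoplus_{\alpha\in\Omega}H_\alpha.$$
Write $P_\alpha$ for the projection onto $H_\alpha$. Then $|\Omega|\leq\cc$, and each $H_\alpha$ is separable and infinite dimensional. The elements of $C$ that have finite rank on $H_\alpha$ form a proper ideal, so every non-zero element of $C$ has infinite rank on $H_\alpha$.

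Each pure state of $C$ is implemented by a unit vector $\xi\in H$ which lies in one of the summands and is unique up to a scalar. A peak sequence $(e_n)$ for this state will also be called a peak sequence for $\xi$. By Lemma \ref{peak}(ii), it converges strongly on $H$ to the projection onto $\C\xi$.

The next lemma provides the unitaries that we shall adjoin.

\begin{lemma}\label{unitaries}
Let $\xi$ be a unit vector in one of the summands of $H$. Then there is a peak sequence $(e_n)$ for $\xi$ with the following property. For each $s\in\{0,1\}^\N$ there are a unit vector $\eta^s$ in one of the summands, a peak sequence $(f_n^s)$ for $\eta^s$, and a unitary $u^s\in\B(H)$, such that:
\begin{enumerate}
\item[\rm (i)] $u^s\xi=\eta^s$, and $u^s(1-e_n)=(1-f^s_n)u^s\in C$ for all $n\in\N$;
\item[\rm (ii)] if $s\neq t$, then $\|f_n^sf_n^t\|<1/2$ for some $n\in\N$.
\end{enumerate}
The set $\{\eta^s:s\in\{0,1\}^\N\}$ meets $\cc$ different summands of $H$.
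\end{lemma}

\begin{proof}
Suppose that $\xi\in H_\alpha$, let $\phi$ be the state that it implements, and let $(g_j)$ be a peak sequence for $\phi$. We first find unitaries $w_j\in C$ such that
\begin{equation}\label{eq:w}
\phi(w_j)=0,\qquad g_j(w_j-1)=w_j-1=(w_j-1)g_j.
\end{equation}
As $g_{j+2}H_\alpha$ is infinite dimensional, it contains a unit vector $\zeta$ orthogonal to $\xi$. Both $\xi$ and $\zeta$ are fixed by $g_{j+1}$. By Kadison's theorem some self-adjoint $x\in C$ interchanges $\xi$ and $\zeta$, and then so does $y=g_{j+1}xg_{j+1}$. Since $g_jy=y=yg_j$, the unitary $w_j=\exp(i\pi y/2)$, which maps $\xi$ to $i\zeta$, satisfies \eqref{eq:w}.

Let $(c_l)$ be dense in $C$. We shall choose integers $j_1<j_2<\cdots$, and write
$$e_n=g_{j_n},\qquad v_n^s=w_{j_1}^{s_1}w_{j_2}^{s_2}\cdots w_{j_{n-1}}^{s_{n-1}},\qquad f_n^s=v_n^se_n(v_n^s)^*,$$
with $v_1^s=1$. Once $j_1,\ldots,j_{n-1}$ are known, the unitaries $v_n^s$ are determined and are finite in number. By Lemma \ref{peak}(i) we can take $j_n$ so large that
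\begin{equation}\label{eq:excise}
\big\|e_n\big(v^*c_lv-\phi(v^*c_lv)1\big)e_n\big\|<1/n\qquad(l\leq n,\ v=v_n^s,\ s\in\{0,1\}^\N)
\end{equation}
and, if $n\geq2$,
\begin{equation}\label{eq:separate}
\|e_nw_{j_{n-1}}e_n\|<1/2.
\end{equation}

Fix $s$, and omit it from the notation for the moment. By \eqref{eq:w} we have $w_{j_k}(1-e_n)=1-e_n=(1-e_n)w_{j_k}$ for $k\geq n$. Therefore
\begin{equation}\label{eq:v}
v_k(1-e_n)=v_n(1-e_n),\qquad f_n=v_ke_nv_k^*\qquad(k\geq n).
\end{equation}
It follows that $f_nf_{n+1}=f_{n+1}$, and that any weak*-cluster point of the states $c\mapsto\phi(v_k^*cv_k)$ equals $1$ at every $f_n$. If $\psi$ is any state with this property, then $\psi(c_l)=\psi(f_nc_lf_n)$ and $\psi(f_n^2)=1$, so that $\psi(c_l)=\lim_n\phi(v_n^*c_lv_n)$ by \eqref{eq:excise}. Thus $\psi$ is unique, and $(f_n)$ is a peak sequence for $\psi$. Let $\eta\in H$ implement the pure state $\psi$.

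The subspaces $(1-e_n)H$ increase and have dense union in $\xi^\perp$, and likewise the subspaces $(1-f_n)H$ have dense union in $\eta^\perp$. By \eqref{eq:v}, the unitaries $v_k$ converge strongly on $\xi^\perp$ to an isometry which maps $(1-e_n)H$ onto $(1-f_n)H$ for each $n$, and which therefore maps $\xi^\perp$ onto $\eta^\perp$. Extend it to a unitary $u$ by setting $u\xi=\eta$. Then
$$u(1-e_n)=v_n(1-e_n)=(1-f_n)u,$$
as this holds on $\xi^\perp$ by \eqref{eq:v}, and all three operators vanish at $\xi$. This proves (i).

Suppose that $s$ and $t$ first differ in the $(n-1)$th place. Then $(v_n^s)^*v_n^t=w_{j_{n-1}}^{\pm1}$, so (ii) follows from \eqref{eq:separate}. Moreover
$$|\langle\eta^s,\eta^t\rangle|=|\langle f_n^s\eta^s,f_n^t\eta^t\rangle|<1/2,$$
and so $\|\eta^s-\eta^t\|>1$. Each summand of $H$, being separable, contains $\eta^s$ for only countably many $s$, and the last assertion follows.
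\end{proof}

We can now define the algebra. By Lemma \ref{unitaries} we have $|\Omega|=\cc$, and we identify $\Omega$ with the set of ordinals less than the initial ordinal $\cc$. Fix unit vectors $\xi_\alpha\in H_\alpha$. By recursion on $\alpha$, use the lemma to choose an ordinal $\sigma(\alpha)\in\Omega$, a unit vector $\eta_\alpha\in H_{\sigma(\alpha)}$, peak sequences $(e_n^\alpha)$ and $(f_n^\alpha)$ in $C$ for $\xi_\alpha$ and $\eta_\alpha$, and a unitary $u_\alpha\in\B(H)$, such that
\begin{equation}\label{eq:u}
u_\alpha\xi_\alpha=\eta_\alpha,\qquad u_\alpha(1-e_n^\alpha)=(1-f_n^\alpha)u_\alpha\in C\qquad(n\in\N),
\end{equation}
and such that $\sigma$ is injective and $\sigma(\alpha)>\alpha$. This is possible because fewer than $\cc$ values of $\sigma(\alpha)$ are excluded at each step. Let $A$ be the norm-closed subalgebra of $\B(H)$ generated by $C$ and the operators $u_\alpha\ (\alpha\in\Omega)$, and let $D$ be the C*-algebra generated by $A$.

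We note two consequences of \eqref{eq:u}. First,
\begin{equation}\label{eq:factor}
1-e_n^\alpha=c_n^\alpha u_\alpha,\qquad\text{where }c_n^\alpha=\big(u_\alpha(1-e_n^\alpha)\big)^*\in C\text{ and }\|c_n^\alpha\|\leq1.
\end{equation}
Secondly,
\begin{equation}\label{eq:triangular}
u_\alpha=u_\alpha^\circ+\langle\,\cdot\,,\xi_\alpha\rangle\eta_\alpha,
\end{equation}
where $u_\alpha^\circ$ is the strong limit of the elements $u_\alpha(1-e_n^\alpha)$ of $C$, and so commutes with every $P_\beta$. Hence the subspaces $\bigoplus_{\beta\geq\alpha}H_\beta$ and $\bigoplus_{\beta>\alpha}H_\beta$ are invariant under $A$, and the compression
$$\rho_\alpha\colon A\to\B(H_\alpha),\qquad \rho_\alpha(a)=P_\alpha a|_{H_\alpha},$$
is a contractive homomorphism. It extends the given action of $C$, so it makes $H_\alpha$ a simple $A$-module. We thus obtain maximal left ideals
$$M(\zeta)=\{a\in A:\rho_\alpha(a)\zeta=0\}\qquad(\alpha\in\Omega,\ \zeta\in H_\alpha\setminus\{0\}).$$

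Write $\cS$ for the semigroup generated by the operators $u_\alpha$ and the unitary elements of $C$. Its members lie in $A$ and are unitary operators on $H$. In particular, for $w\in\cS$ the map $a\mapsto aw$ is an isometry of $A$ onto the closed left ideal $Aw$.

\begin{lemma}\label{principal}
Let $\alpha\in\Omega$. Then $M(\xi_\alpha)=Au_\alpha$, and $A/Au_\alpha$ is isometric to $H_\alpha$. For each non-zero $\zeta\in H_\alpha$ there exists $w\in\cS$ with $M(\zeta)=Aw$.
\end{lemma}

\begin{proof}
Since $P_\alpha\eta_\alpha=0$, we have $Au_\alpha\subset M(\xi_\alpha)$. Let $q\colon A\to A/Au_\alpha$ be the quotient map, and let $c\in C$. The inclusion just noted gives $\|q(c)\|\geq\|c\xi_\alpha\|$. On the other hand $q(c)=q(ce_n^\alpha)$ by \eqref{eq:factor}, and $\|ce_n^\alpha\|\to\|c\xi_\alpha\|$ by Lemma \ref{peak}(i). Hence
\begin{equation}\label{eq:isometry}
\|q(c)\|=\|c\xi_\alpha\|\qquad(c\in C).
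\end{equation}
So $q(C)$ is isometric to $C\xi_\alpha=H_\alpha$, and is therefore closed in $A/Au_\alpha$.

We claim that $q(C)$ is invariant under each $u_\beta$. Given $c\in C$, we have $e_n^\beta c\xi_\alpha\to\lambda\xi_\alpha$, where $\lambda=\langle c\xi_\alpha,\xi_\alpha\rangle$ if $\beta=\alpha$, and $\lambda=0$ otherwise. By \eqref{eq:isometry}, $q(e_n^\beta c)\to\lambda q(1)$. Thus $u_\beta q(e_n^\beta c)\to\lambda q(u_\beta)$, and this limit is zero in both cases. Using \eqref{eq:u}, we obtain
$$u_\beta q(c)=\lim_nq\big(u_\beta(1-e_n^\beta)c\big)\in q(C),$$
as claimed.

It follows that $q(C)$ is an $A$-submodule containing $q(1)$, so $q(C)=A/Au_\alpha$. If $a\in M(\xi_\alpha)$, choose $c\in C$ with $q(c)=q(a)$. Then $c\xi_\alpha=0$, and so $q(a)=0$ by \eqref{eq:isometry}. Hence $M(\xi_\alpha)=Au_\alpha$.

Finally, for a unit vector $\zeta\in H_\alpha$, Kadison's theorem gives a unitary $v\in C$ with $v\zeta=\xi_\alpha$. Then $M(\zeta)=M(\xi_\alpha)v=Au_\alpha v$.
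\end{proof}

It remains to show that $A$ has no other maximal left ideals. This takes three lemmas, the first of which lets us clear denominators in $D$.

\begin{lemma}\label{fractions}
\begin{enumerate}
\item[\rm (i)] For each $w\in\cS$ the Banach space $A/Aw$ is reflexive.
\item[\rm (ii)] There is a dense subalgebra $Q$ of $D$ such that, for any $d_1,\ldots,d_k\in Q$, there exists $w\in\cS$ with $wd_1,\ldots,wd_k\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $w$ is one of the generators of $\cS$, then $A/Aw$ is zero or a Hilbert space. For $w_1,w_2\in\cS$, the space $A/Aw_2w_1$ has the closed subspace $Aw_1/Aw_2w_1\cong A/Aw_2$, with quotient $A/Aw_1$. An extension of one reflexive space by another is reflexive, so the result follows by induction.

(ii) We first verify the Ore condition:
\begin{equation}\label{eq:ore}
\text{for all $w\in\cS$ and $a\in A$ there exists $w'\in\cS$ with $w'a\in Aw$.}
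\end{equation}
This is trivial if $w$ is a unitary element of $C$. If $w=u_\alpha$, put $\zeta=\rho_\alpha(a)\xi_\alpha$. There exists $w'\in\cS$ with $\rho_\alpha(w')\zeta=0$, by Lemma \ref{principal} if $\zeta\neq0$, and trivially otherwise. Then $w'a\in M(\xi_\alpha)=Au_\alpha$. If the condition holds for $w_1$ and $w_2$, we can write $w'a=a_1w_1$ and $w''a_1=a_2w_2$, with $w',w''\in\cS$ and $a_1,a_2\in A$. Then $w''w'a=a_2w_2w_1$, so it holds for $w_2w_1$. This proves \eqref{eq:ore}.

Let $Q=\{d\in D:wd\in A\text{ for some }w\in\cS\}$. By \eqref{eq:ore} we have $ad\in Q$ whenever $a\in A$ and $d\in Q$, and it follows that $Q$ is closed under multiplication. Common denominators exist by induction: if $wd_1,\ldots,wd_{k-1}\in A$, then $wd_k\in Q$, so $w'wd_k\in A$ for some $w'\in\cS$, and $w'w$ serves for all of $d_1,\ldots,d_k$. In particular $Q$ is a linear subspace. So $Q$ is an algebra, and it is dense in $D$ because it contains $C$ and all of the operators $u_\alpha$ and $u_\alpha^*$.
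\end{proof}

Next we describe the pure states of $D$.

\begin{lemma}\label{envelope}
\begin{enumerate}
\item[\rm (i)] For each $\alpha$, the sequence $(e_n^\alpha)$ is a peak sequence in $D$ for the state $d\mapsto\langle d\xi_\alpha,\xi_\alpha\rangle$.
\item[\rm (ii)] Every pure state of $D$ is implemented by a unit vector of $H$.
\item[\rm (iii)] The C*-algebra $D$ is simple.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\sigma$ is injective and $\sigma(\alpha)>\alpha$, the set $\Omega$ is partitioned into chains of the form $\Lambda=\{\gamma,\sigma(\gamma),\sigma^2(\gamma),\ldots\}$, where $\gamma\notin\sigma(\Omega)$. By \eqref{eq:triangular}, each space $H_\Lambda=\bigoplus_{\beta\in\Lambda}H_\beta$ reduces $D$. All three parts will follow from the next assertion.

\smallskip
\textit{Claim.} Let $\tau$ be a representation of $D$ on a Hilbert space $K$, let $\alpha$ belong to the chain $\Lambda$, and let $\zeta\in K$ be a unit vector fixed by every $\tau(e_n^\alpha)$. Then there is an isometry $V\colon H_\Lambda\to K$ which intertwines the actions of $D$ and satisfies $V\xi_\alpha=\zeta$.
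\smallskip

We construct isometries $V_\beta\colon H_\beta\to K\ (\beta\in\Lambda)$, intertwining the actions of $C$, such that $V_\alpha\xi_\alpha=\zeta$ and
\begin{equation}\label{eq:transport}
V_{\sigma(\beta)}\eta_\beta=\tau(u_\beta)V_\beta\xi_\beta\qquad(\beta\in\Lambda).
\end{equation}
By Lemma \ref{peak}(ii), $\zeta$ and $\xi_\alpha$ implement the same state of $C$, so we may set $V_\alpha(c\xi_\alpha)=\tau(c)\zeta$. If $V_\beta$ has been defined, then by \eqref{eq:u} the unit vector $\tau(u_\beta)V_\beta\xi_\beta$ is fixed by every $\tau(f_n^\beta)$. It therefore implements the same state of $C$ as $\eta_\beta$, and \eqref{eq:transport} defines $V_{\sigma(\beta)}$. In the same way, if $V_{\sigma(\beta)}$ has been defined, then $\tau(u_\beta)^*V_{\sigma(\beta)}\eta_\beta$ is fixed by every $\tau(e_n^\beta)$, and \eqref{eq:transport} defines $V_\beta$. Moving forwards and backwards from $\alpha$, we reach each point of $\Lambda$ exactly once.

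The ranges of the $V_\beta$ are mutually orthogonal, because they carry inequivalent irreducible representations of $C$. So together the $V_\beta$ give an isometry $V\colon H_\Lambda\to K$ that intertwines the actions of $C$. Let $\beta\in\Omega$. As $u_\beta(1-e_n^\beta)\in C$, the operators $Vu_\beta$ and $\tau(u_\beta)V$ agree on each $(1-e_n^\beta)H_\Lambda$, and hence on $H_\Lambda\cap\xi_\beta^\perp$. If $\beta\notin\Lambda$ this is all of $H_\Lambda$, and if $\beta\in\Lambda$ they also agree at $\xi_\beta$, by \eqref{eq:transport}. Thus $Vu_\beta=\tau(u_\beta)V$. The same relation holds for $u_\beta^*=u_\beta^{-1}$, and the claim follows.

(i) Apply the claim to the GNS representation of any state of $D$ that equals $1$ at every $e_n^\alpha$.

(ii) Let $\tau$ be an irreducible representation of $D$. Assume that $\tau(e_n^\alpha)\to0$ strongly for every $\alpha$. Then each $\tau(u_\alpha)$ is the strong limit of the elements $\tau(u_\alpha(1-e_n^\alpha))$ of $\tau(C)$, so $\tau(C)$ and $\tau(D)$ have the same commutant. Thus $\tau|_C$ is irreducible, and so is equivalent to the representation on some $H_\alpha$. This contradicts the assumption, since $e_n^\alpha\xi_\alpha=\xi_\alpha$. By Lemma \ref{peak}(ii), the claim therefore applies to $\tau$ for some $\alpha$. The isometry $V$ is onto because $\tau$ is irreducible, and (ii) follows.

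(iii) Let $J$ be a proper closed ideal of $D$, and let $\alpha\in\Omega$. Since $C$ is simple and unital, it embeds in $D/J$, so the state of $C$ implemented by $\xi_\alpha$ extends to a state of $D$ vanishing on $J$. The corresponding GNS representation annihilates $J$, and its cyclic vector is fixed by every $e_n^\alpha$. By the claim, $J$ annihilates $H_\alpha$. As $\alpha$ was arbitrary, $J=\{0\}$.
\end{proof}

The third lemma is a standard perturbation result.

\begin{lemma}\label{reflexive}
Let $(T_t)_{0\leq t\leq1}$ be a norm-continuous path of operators on a Banach space $E$, each of which is bounded below. If $E/T_0E$ is reflexive, then so is $E/T_1E$.
\end{lemma}

\begin{proof}
Write $F_t=E/T_tE$, and let $\widetilde T_t$ be the operator induced by $T_t^{**}$ on $E^{**}/E$. The sequence $0\to E\to E\to F_t\to0$ and its bidual are exact, and hence so is the quotient sequence
$$0\longrightarrow E^{**}/E\xrightarrow{\ \widetilde T_t\ }E^{**}/E\longrightarrow F_t^{**}/F_t\longrightarrow0.$$
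Thus $\widetilde T_t$ is bounded below, and it is invertible exactly when $F_t$ is reflexive. Since $t\mapsto\widetilde T_t$ is continuous and $\widetilde T_0$ is invertible, so is $\widetilde T_1$.
\end{proof}

\begin{proposition}\label{classification}
Every maximal left ideal of $A$ is equal to $M(\zeta)$, for some $\alpha\in\Omega$ and some non-zero $\zeta\in H_\alpha$.
\end{proposition}

\begin{proof}
Let $M$ be a maximal left ideal of $A$. Suppose first that $M$ generates a proper left ideal of $D$. Then $M\subset L_\phi$ for some pure state $\phi$ of $D$, so by Lemma \ref{envelope}(ii) there is a non-zero $\zeta\in H$ with $M\zeta=\{0\}$. Let $\alpha$ be the least ordinal for which $P_\alpha\zeta\neq0$. Since $\bigoplus_{\beta>\alpha}H_\beta$ is invariant under $A$, we have $\rho_\alpha(a)P_\alpha\zeta=P_\alpha a\zeta=0$ for $a\in M$. Hence $M=M(P_\alpha\zeta)$ by maximality.

Otherwise there are $b_1,\ldots,b_k\in M$ with $1\in Db_1+\cdots+Db_k$. By Lemma \ref{fractions}(ii) there are $d_1,\ldots,d_k\in D$ and $w\in\cS$ such that $\|1-\sum_id_ib_i\|<1$ and $wd_i\in A$ for each $i$. Setting $m=\sum_iwd_ib_i$, we have
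\begin{equation}\label{eq:near}
m\in M,\qquad\|w-m\|<1.
\end{equation}
The operators $a\mapsto a(w+t(m-w))\ (0\leq t\leq1)$ on $A$ are all bounded below. By Lemmas \ref{fractions}(i) and \ref{reflexive}, the space $A/Am$ is reflexive. Hence so is its quotient $X=A/M$, which is a simple $A$-module with $\|ax\|\leq\|a\|\|x\|\ (a\in A,\ x\in X)$.

We claim that there exist $\alpha\in\Omega$ and $z\in X\setminus\{0\}$ with $e_n^\alpha z=z$ for all $n$. Assume not, and let $\alpha\in\Omega$ and $x\in X$. Every weak cluster point of the bounded sequence $(e_n^\alpha x)$ is fixed by all of the $e_n^\alpha$, and so is zero. By reflexivity, $(1-e_n^\alpha)x\to x$ weakly. Now \eqref{eq:factor} gives
$$\|x\|\leq\liminf_n\|(1-e_n^\alpha)x\|=\liminf_n\|c_n^\alpha u_\alpha x\|\leq\|u_\alpha x\|.$$
Thus each $u_\alpha$ acts isometrically on $X$. The unitary elements of $C$ do so as well, and therefore so does $w$. Taking $x=1+M$, we find from \eqref{eq:near} that $\|x\|=\|wx\|=\|(w-m)x\|<\|x\|$. This contradiction proves the claim.

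Take $\alpha$ and $z$ as in the claim, and suppose that $a\in A$ and $az=0$. By Lemma \ref{envelope}(i) we may apply Lemma \ref{peak}(i) in $D$, and so for every $c\in C$ we have
$$0=e_n^\alpha caz=e_n^\alpha cae_n^\alpha z\longrightarrow\langle ca\xi_\alpha,\xi_\alpha\rangle z.$$
Hence $a\xi_\alpha$ is orthogonal to $C\xi_\alpha=H_\alpha$, that is, $a\in M(\xi_\alpha)$. The annihilator of $z$ is a maximal left ideal, so it is equal to $M(\xi_\alpha)$. Therefore $X\cong A/M(\xi_\alpha)\cong H_\alpha$ as $A$-modules, and $M=M(\zeta)$, where $\zeta\in H_\alpha$ corresponds to $1+M$.
\end{proof}

We can now assemble the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
(i) This is immediate from Proposition \ref{classification} and Lemma \ref{principal}.

(ii) If the unit vector $\zeta\in H_\alpha$ implements the pure state $\phi$ of $C$, then $M(\zeta)\cap C=L_\phi$. Every maximal left ideal of $C$ arises in this way. Moreover $L_\phi$ determines $\phi$, hence $\C\zeta$, and hence $M(\zeta)$. The result now follows from Proposition \ref{classification}.

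(iii) Let $\alpha\in\Omega$. By \eqref{eq:triangular}, the projection $P_\alpha$ commutes modulo compact operators with the generators of $D$, and so with all of $D$. Compression to $H_\alpha$ therefore induces a unital $*$-homomorphism from $D$ into the Calkin algebra of $H_\alpha$. This is isometric, because $D$ is simple, and it follows that $\rho_\alpha\colon A\to\B(H_\alpha)\cong\B(\ell^2)$ is isometric.

Let $J$ be a proper two-sided ideal of $A$. By Proposition \ref{classification}, $J\subset M(\zeta)$ for some $\alpha$ and some non-zero $\zeta\in H_\alpha$. Then $\rho_\alpha(J)H_\alpha=\rho_\alpha(J)\rho_\alpha(A)\zeta=\{0\}$, so $J=\{0\}$.

(iv) Consider the least ordinal $0\in\Omega$, and write $e_n=e_n^0$. Since $H_0^\perp$ is invariant under $A$, we have $a^*H_0\subset H_0$ for all $a\in A$. Set $R=\{a\in A:a^*\xi_0=0\}$, which is a proper, closed right ideal. If $a\in A\setminus R$, then $c^*a^*\xi_0=\xi_0$ for some $c\in C$, and so $1-ac\in R$. Hence $R$ is maximal. By Lemmas \ref{envelope}(i) and \ref{peak}(i), we have $\|e_na\|=\|a^*e_n\|\to0$ for each $a\in R$.

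Assume that $R=a_1A+\cdots+a_kA$. By the open mapping theorem there is a constant $\kappa$ such that $\|e_na\|\leq\kappa\|a\|\max_i\|e_na_i\|$ for all $a\in R$ and $n\in\N$. So for some $n$ we have $\|e_na\|\leq\|a\|/2\ (a\in R)$. Taking $a=1-e_l$ and letting $l\to\infty$, we see that $\|e_n\zeta\|\leq\|\zeta\|/2$ for all $\zeta\in\xi_0^\perp$. This is impossible, because $e_n$ is the identity on the infinite dimensional space $e_{n+1}H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding}]
The given algebra embeds isometrically in a separable, unital, infinite dimensional C*-algebra $C_0$. Taking the direct sum of countably many copies of a faithful representation on a separable space, we embed $C_0$ unitally in the Calkin algebra, which is simple. By \cite[Proposition 2.2]{Bl}, every separable C*-subalgebra of a simple C*-algebra is contained in a separable, simple C*-subalgebra. Thus $C_0$ lies in an algebra $C$ to which Theorem \ref{main} applies.
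\end{proof}

We turn to the two positive results. The first uses the separated family of peak sequences that we have already constructed.

\begin{proof}[Proof of Theorem \ref{density}]
Let $(f_n^s)\ (s\in\{0,1\}^\N)$ be as in Lemma \ref{unitaries}. For each $s$, the increasing union $\bigcup_nB(1-f_n^s)$ is a left ideal. It is proper, because $(1-f_n^s)f_{n+1}^s=0$ and $f_{n+1}^s\neq0$. Choose a maximal left ideal $M_s$ containing it.

Assume that each $M_s$ has a finite generating set $x_1^s,\ldots,x_{k(s)}^s$. By the open mapping theorem we may rescale the generators so that every $b\in M_s$ with $\|b\|\leq1$ has the form $\sum_ib_ix_i^s$ with $\sum_i\|b_i\|\leq1$. Suppose that $s\neq t$ and $k(s)=k(t)$, and choose $n$ with $\|f_n^sf_n^t\|<1/2$. From the identity
$$1=(1-f_n^s)+f_n^sf_n^t+f_n^s(1-f_n^t)$$
and the fact that $\dist(1,M_t)=1$, we obtain
$$\frac12<\dist(1-f_n^s,M_t)\leq\max_i\|x_i^s-x_i^t\|.$$
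Hence, for each $k\in\N$, the cardinality of $\{s:k(s)=k\}$ is at most the density character of $B^k$, which equals that of $B$. These countably many sets cover $\{0,1\}^\N$, so the density character of $B$ is at least $\cc$, contrary to hypothesis.
\end{proof}

The last theorem depends on a dichotomy for a single principal maximal left ideal. Here a left ideal has \textit{finite length} if it has a finite composition series as a left module.

\begin{lemma}\label{dichotomy}
Let $B$ be a unital Banach algebra, and let $M=Bm$ be a maximal left ideal. Then either $0$ is an interior point of the spectrum of $m$, or there is a left ideal of finite length which is not contained in $M$.
\end{lemma}

\begin{proof}
Put $I_k=Bm^k\ (k\geq0)$. The preimage of $I_{k+1}$ under the surjection $B\to I_k$, $b\mapsto bm^k$, is a left ideal containing $M$, and so is $M$ or $B$. Hence each $I_k/I_{k+1}$ is simple or zero. It also follows, by induction and the open mapping theorem, that each $I_k$ is closed. Let $T$ denote right multiplication by $m$.

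Suppose that the sequence $(I_k)$ is strictly decreasing, and set $I=\bigcap_kI_k$. For each $k$ the map $I_k/I_{k+1}\to I_{k+1}/I_{k+2}$ induced by $T$ is a surjection of simple modules, and so is injective. Thus $T$ induces an injective operator $\overline T$ on $B/I$, whose range is the proper closed subspace $M/I$. So $\overline T$ is bounded below and not surjective, and the same is true of $\overline T-\lambda$ for all sufficiently small $\lambda\in\C$. For these $\lambda$ we have $B(m-\lambda1)\neq B$, and the first alternative holds.

Now suppose that $I_k=I_{k+1}$ for some $k\geq1$, and that the first alternative fails. Choose $\lambda_j\to0$ with each $m-\lambda_j1$ invertible. The restriction of $T$ to $I_k$ is surjective. Since the surjective operators form an open set, the injective operators $(T-\lambda_j)|_{I_k}$ are invertible for large $j$. Hence $T|_{I_k}$ is invertible, and it follows that $B=I_k\oplus N$, where $N=\ker T^k$. The left ideal $N\cong B/I_k$ has finite length, and it is not contained in $M$ because $I_k\subset M$.
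\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
By Lemma \ref{dichotomy}, the sum of all left ideals of finite length is contained in no maximal left ideal, and so it contains $1$. Thus $B$ is a sum of finitely many such ideals, and itself has finite length. Every left ideal of $B$ is therefore finitely generated, and $B$ is finite dimensional by the theorem of Sinclair and Tullo \cite{ST}.
\end{proof}

\textit{Remark.}
Two questions are left open by our construction. First, is there a separable, simple, infinite dimensional, unital Banach algebra whose maximal left ideals are all finitely generated? By Theorem \ref{density} it could not be obtained by enlarging a simple, infinite dimensional C*-algebra. Secondly, can the maximal left ideals and the maximal right ideals of a simple, infinite dimensional, unital Banach algebra all be principal? The least element of $\Omega$ is responsible for Theorem \ref{main}(iv), but the well-ordering cannot simply be discarded, since the first paragraph of the proof of Proposition \ref{classification} depends on it.

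\end{document}
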